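\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pf}{\begin{proof}}
\newcommand{\epf}{\end{proof}}
\newcommand{\ku}{\Bbbk}
\newcommand{\I}{\mathbb I}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\ug}{\mathfrak u}
\newcommand{\g}{\mathfrak g}
\newcommand{\mg}{\mathfrak m}
\newcommand{\pg}{\mathfrak p}
\newcommand{\ot}{\otimes}
\newcommand{\ad}{\operatorname{ad}}
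\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tor}{\operatorname{Tor}}

\begin{document}

\title[Zero divisors in restricted enveloping algebras]
{On zero divisors in restricted enveloping algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Petrogradsky asked whether the restricted enveloping algebra of a restricted Lie algebra without nonzero algebraic elements is a domain. This is the Lie analogue of Kaplansky's zero divisor problem. The answer is shown to be positive over every algebraically closed field of positive characteristic, with no further hypothesis on the Lie algebra. An embedding into a division ring is also obtained. Counterexamples are constructed over every field of positive characteristic that is not algebraically closed.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
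Restricted enveloping algebras resemble modular group algebras in many respects. In particular, Kaplansky's problem on zero divisors makes sense for them.

Let $L$ be a restricted Lie algebra, of any dimension, over a field $\ku$ of characteristic $p>0$. The restricted enveloping algebra $\ug(L)$ is the quotient of $U(L)$ by the ideal generated by the central primitive elements
\begin{align*}
\xi(x) &= x^p - x^{[p]}, & x&\in L.
\end{align*}
An element of $L$ is \emph{algebraic} if it generates a finite-dimensional restricted subalgebra. We say that $L$ is \emph{torsion-free} if $0$ is its only algebraic element. This condition is necessary for $\ug(L)$ to be a domain. Petrogradsky asked whether it is sufficient \cite[Problem 3.59]{Dn}; the question is recorded as open in \cite[\S 3]{SU}.

The answer is easily seen to be positive when $L$ is free, or when $L$ is abelian and $\ku$ is perfect. The closest general results that we know concern other enveloping algebras. Cohn embedded $U(L)$ in a division ring \cite{Co}. Aubry and Lemaire showed that the enveloping algebra of a graded Lie algebra, in the super sense, is a domain if no odd $x \neq 0$ satisfies $[x,x]=0$ over the algebraic closure \cite{AL}. Group algebras of torsion-free elementary amenable groups are domains \cite{KLM}. On the other hand, recent preprints give torsion-free groups whose group algebras in positive characteristic have zero divisors \cite{OA,Iv}, or are domains that embed in no division ring \cite{MD}.

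We answer Petrogradsky's question over every field.

\begin{enumerate}[leftmargin=*]
\item Assume that $\ku$ is algebraically closed. If $L$ is torsion-free, then $\ug(L)$ is a domain and embeds in a division ring. Hence the same holds over any field when $L\ot\overline{\ku}$ is torsion-free. See Theorem \ref{th:main}.

\medbreak
\item Still for $\ku$ algebraically closed, a subspace $W\subseteq L$ of dimension $n < \infty$ defines an intermediate Hopf algebra
\begin{align*}
U(L) \twoheadrightarrow U_W(L) \coloneqq U(L)/(\xi(x): x\in W) \twoheadrightarrow \ug(L).
\end{align*}
It is a domain if and only if $x^{[p]}\notin\ku x$ for all $0\neq x\in W$. The reason is that, under this condition, $p^n$ divides the rank of the graded module associated with any finitely generated $U_W(L)$-module. See Theorems \ref{th:rank} and \ref{th:intermediate}.

\medbreak
\item Assume that $\ku$ is not algebraically closed; for instance, it may be finite. Then there is a finitely generated nilpotent torsion-free $L$ such that $\ug(L)$ has zero divisors. See Theorem \ref{th:counterexample}.
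\end{enumerate}

Our setting resembles that of Andruskiewitsch and Pe\~na Pollastri \cite[\S\S 2, 3]{AP}. They cover the restricted Jordan plane and its double by domains in which suitable $p$-th powers are central. They obtain intermediate Hopf algebras by killing only some primitive $p$-th powers, and they read off ring-theoretical properties of the cover from a filtration with commutative graded algebra. We consider intermediate quotients of $U(L)\twoheadrightarrow\ug(L)$, since a relation $ab=0$ in $\ug(L)$ already holds in some $U_W(L)$. The new difficulty is that $\gr U_W(L)$ has nilpotent elements and need not be noetherian.

To overcome it we consider the connections $\delta + a$ with $a$ a truncated jet in $W$. The condition in (2) says that, on the nonzero connections with vanishing $p$-curvature, infinitesimal translation and dilation are independent. This forces certain Hilbert series to take integral values at a $p$-th root of unity. A degeneration with two parameters identifies such a value, up to sign, with the rank divided by $p^n$.

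Several ingredients are classical. The passage from integrality of ranks to absence of zero divisors follows the case of groups \cite{FS,KLM}. The space of connections is an infinitesimal analogue of the set of $p$-tuples in McKay's proof of Cauchy's theorem \cite{Mc}. We also use $p$-curvature \cite{Ka}, Euler characteristics of $p$-complexes \cite{KQ}, periodic resolutions over hypersurfaces \cite{Ei} and deformation to the normal cone \cite{Fu}.

\subsection*{Conventions}
We write $\I_n=\{1,\dots,n\}$. Modules are left modules. Degrees are written multiplicatively, as Laurent monomials, and the Hilbert series of a graded vector space $N$ is denoted by $H_N$. We fix a primitive $p$-th root of unity $\zeta\in\mathbb C$. By \emph{Jacobson's formula} we mean that $(X+Y)^p - X^p - Y^p$ is a Lie polynomial in $X$ and $Y$, whose part linear in $Y$ is
\begin{align}\label{eq:jacobson}
(\ad X)^{p-1}(Y) = \sum_{i=0}^{p-1} X^i\, Y X^{p-1-i},
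\end{align}
see \cite[V.7]{Ja}.

\section{Intermediate enveloping algebras}\label{sec:intermediate}

In Sections \ref{sec:intermediate}, \ref{sec:hilbert} and \ref{sec:rank} the field $\ku$ is algebraically closed and the dimension of $L$ is at most countable.

\subsection{The algebras and their filtrations}
We fix a subspace $W\subseteq L$ of dimension $n\in\N$ and a basis $e_1,e_2,\dots$ of $L$ whose first $n$ elements span $W$. Since $\xi$ is $p$-semilinear,
\begin{align*}
A \coloneqq U_W(L) = U(L)/(\xi(e_1),\dots,\xi(e_n)).
\end{align*}

\begin{definition}
The subspace $W$ is \emph{admissible} if $x^{[p]}\notin\ku x$ for every nonzero $x\in W$.
\end{definition}

Let $(F_jA)_{j\in\N_0}$ be the image of the standard filtration of $U(L)$. We set
\begin{align*}
S &= S(L) = \ku[e_1,e_2,\dots], & S' &= \ku[e_i: i>n].
\end{align*}

\begin{lemma}\label{lema:pbw}
We have $\gr A\simeq S/(e_1^p,\dots,e_n^p)$. In particular $\gr A$ is a free $S'$-module of rank $p^n$.
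\end{lemma}

\pf
The symbol of $\xi(e_i)$ is $e_i^p$. By the PBW theorem, $U(L)$ is free over the central polynomial algebra $\ku[\xi(e_i): i\in\I_n]$. A basis consists of the ordered monomials in which $e_1,\dots,e_n$ have exponents $<p$. Those of degree $\leq j$ give a basis of $F_jA$.
\epf

If $G$ is a $\gr A$-module, then $\ell(G)$ denotes its rank over $S'$. An $A$-module $M$ generated by a finite-dimensional subspace $M_0$ is filtered by $F_jM = F_jA\cdot M_0$. Our aim is to prove that $p^n$ divides $\ell(\gr M)$ when $W$ is admissible.

\subsection{A family of connections}
Let $\cO=\ku[s_{j,i}: j\in\I_p,\, i\in\I_n]$ be the algebra of polynomial functions on $W^p$. We grade it by $\deg s_{j,i}=\tau^j$, and call the exponent of $\tau$ the \emph{weight}. Let $\delta$ be the derivation of $\cO$ given by
\begin{align*}
\delta(s_{j,i}) &= s_{j+1,i}, \quad j<p, & \delta(s_{p,i}) &= 0.
\end{align*}
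It has degree $\tau$, and $\delta^p=0$ because $\delta^p$ is a derivation that kills the generators. We extend $\delta$ to $\cO\ot U(L)$ by letting it act on the first factor, and set
\begin{align*}
a_j &= \sum_{i\in\I_n} s_{j,i}\ot e_i, \quad j\in\I_p, & \nabla &= \delta+\ad a_1.
\end{align*}
Let $a_1^{[p]}\in\cO\ot L$ be the polynomial map $(x_1,\dots,x_p)\mapsto x_1^{[p]}$.

\begin{lemma}\label{lema:curvature}
There is an element $\psi\in\cO\ot L$ of weight $p$ with the following properties.
\begin{enumerate}[leftmargin=*,label=\rm{(\roman*)}]
\item\label{item:curv1} $\psi = a_p + a_1^{[p]}+\beta$, where $\beta$ is a linear combination of iterated brackets of length $\geq 2$ in $a_1,\dots,a_{p-1}$.
\item\label{item:curv2} $\nabla(\psi)=0$ and $\nabla^p=\ad\psi$.
\item\label{item:curv3} For any $A$-module $M$, we have $(\delta+a_1)^p=\psi$ on $\cO\ot M$.
\end{enumerate}
\end{lemma}

\pf
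In the Ore extension $(\cO\ot U(L))[\partial;\delta]$ we have $(\ad\partial)^{j-1}(a_1)=a_j$. Jacobson's formula gives $(\partial+a_1)^p=\partial^p+a_1^p+a_p+\beta$, with $\beta$ of weight $p$ and of the form stated in \ref{item:curv1}. Define $\psi$ by \ref{item:curv1}. Then
\begin{align*}
(\partial+a_1)^p - \psi = \partial^p+\sum_{i\in\I_n}s_{1,i}^p\ot\xi(e_i).
\end{align*}
The right-hand side is central, whence \ref{item:curv2}. It acts as $0$ on $\cO\ot M$, whence \ref{item:curv3}.
\epf

Write
\begin{align*}
\psi &= \sum_{i\in\I_r}\phi_i\ot e_i, \quad r\geq n, & I &= (\phi_1,\dots,\phi_r)\subseteq\cO.
\end{align*}
Since $\delta(\psi)=-[a_1,\psi]$, we have $\delta(I)\subseteq I$. By Lemma \ref{lema:curvature} \ref{item:curv1},
\begin{align}\label{eq:top}
\phi_i - s_{p,i} &\in \ku[s_{j,l}: j<p,\ l\in\I_n], & i&\in\I_n.
\end{align}
Let $Z\subseteq W^p$ be the zero set of $I$. Admissibility enters through the next lemma.

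\begin{lemma}\label{lema:free}
Assume that $W$ is admissible. For every $0\neq\mathbf x\in Z$ there is a homogeneous $g\in\cO$ such that $\delta^{p-1}(g)$ has weight prime to $p$ and does not vanish at $\mathbf x$.
\end{lemma}

\pf
Let $\mathbf x=(x_1,\dots,x_p)$. By \eqref{eq:top} some coordinate $s$ of weight $j<p$ does not vanish at $\mathbf x$. Let $E$ be the derivation that multiplies each homogeneous element by its weight. Choose $c\in\ku$ such that $\theta=\delta-cE$ satisfies $\theta(s)(\mathbf x)=0$.

Suppose that $\theta(s')(\mathbf x)=0$ for every coordinate $s'$. Then $x_{l+1}=c\,l\,x_l$ for all $l<p$. Thus $x_1\neq0$ and all the $x_l$ lie in $\ku x_1$. It follows that $0=\psi(\mathbf x)=x_p+x_1^{[p]}$, contrary to admissibility.

Hence $\theta(s')(\mathbf x)\neq0$ for some coordinate $s'$, say of weight $j'$. If $s'(\mathbf x)=0$, put $\eta=s'$. Otherwise put $\eta=(s')^j-\gamma s^{j'}$, with $\gamma\in\ku$ chosen so that $\eta(\mathbf x)=0$. In both cases $\eta$ is homogeneous, $\eta(\mathbf x)=0$ and $\delta(\eta)(\mathbf x)=\theta(\eta)(\mathbf x)\neq0$. For $\epsilon\in\{0,1\}$, the Leibniz rule gives
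\begin{align*}
\delta^{p-1}(\eta^{p-1}s^\epsilon)(\mathbf x) = (p-1)!\ \delta(\eta)(\mathbf x)^{p-1}\,s(\mathbf x)^\epsilon\neq0.
\end{align*}
The weights for the two values of $\epsilon$ differ by $j$, so one of them is prime to $p$.
\epf

\subsection{Values at a root of unity}
Let $N$ be a finitely generated graded module over a finitely generated commutative graded algebra, with a grading for which Hilbert series are defined. Let $d$ be a module endomorphism of degree $q$ such that $d^p=0$. We set $\mathsf H(N)=\ker d^{p-1}/dN$.

\begin{lemma}\label{lema:p-complex}
There are graded submodules $K_1,\dots,K_{p-1}$ of $\mathsf H(N)$ such that
\begin{align*}
H_N = (1+q+\dots+q^{p-1})\,H_{N/dN} - \sum_{j\in\I_{p-1}}q^jH_{K_j}.
\end{align*}
\end{lemma}

\pf
The map $d^j\colon N/dN\to d^jN/d^{j+1}N$ is surjective and has degree $q^j$. Its kernel is $K_j=(\ker d^j+dN)/dN$. Now sum over $0\leq j<p$.
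\epf

\begin{prop}\label{prop:integral}
Assume that $W$ is admissible. Let $N$ be a finitely generated graded $\cO/I$-module with a $\ku$-linear endomorphism $d$ of degree $\tau$ such that $d^p=0$ and $[d,f]=\delta(f)$ for all $f\in\cO$. Then $H_N(\tau)$ has no pole at $\zeta$, and $H_N(\zeta)\in\Z[\zeta]$.
\end{prop}

\pf
By Lemma \ref{lema:free} there are finitely many homogeneous $b_i=\delta^{p-1}(g_i)$, of positive weights prime to $p$, whose only common zero on $Z$ is $0$. Then $\cO/I$ is a finite module over $B=\ku[b_1,b_2,\dots]$, and so is $N$. The map $d$ is $B$-linear because $\delta(b_i)=0$. By \eqref{eq:jacobson}, $b_i$ acts on $N$ as $\sum_l d^lg_i\,d^{p-1-l}$; hence it kills $\mathsf H(N)$. Thus $\dim\mathsf H(N)<\infty$. Finally $H_{N/dN}$ has no pole at $\zeta$, since the weights of the $b_i$ are prime to $p$. The claim follows from Lemma \ref{lema:p-complex}.
\epf

\section{Hilbert series in infinitely many variables}\label{sec:hilbert}

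The modules that we shall meet are finitely generated over a polynomial algebra in countably many variables, but they need not be finitely presented. Here we attach to them a substitute for the Hilbert series.

\subsection{Finitely presented modules}
Consider the polynomial algebras
\begin{align*}
P &= \ku[s_{j,i}: j\in\I_{p-1},\, i\in\I_n][z_1,\dots,z_r,\lambda,\mu], & \Omega &= P\ot S.
\end{align*}
They are graded by the Laurent monomials in $\tau$, $v$, $w$, as follows:
\begin{align}\label{eq:degrees}
\begin{aligned}
\deg s_{j,i} &= \tau^j, & \deg z_i &= \tau^pw^{-1}, & \deg e_i &= t\coloneqq v^pw,\\
\deg\lambda &= v, & \deg\mu &= w.
\end{aligned}
\end{align}
Each of these monomials has positive total degree. Hence a finitely generated graded $P$-module $N$ has a Hilbert series, which is a Laurent polynomial divided by
\begin{align}\label{eq:denominator}
(1-v)(1-w)(1-\tau^pw^{-1})^r\prod_{j\in\I_{p-1}}(1-\tau^j)^n.
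\end{align}
The factor $1-v$ can be omitted if $\lambda N=0$, and $1-w$ can be omitted if $\mu N=0$. Moreover,
\begin{align}\label{eq:specialization}
(1-v)H_N\big\vert_{v=1} &= H_{N/(\lambda-1)N}, & (1-w)H_N\big\vert_{w=1} &= H_{N/(\mu-1)N}.
\end{align}
Indeed, these equalities hold for free modules, and setting $\lambda=1$ or $\mu=1$ is exact on graded modules.

Let $\Omega_m=P[e_1,\dots,e_m]$. The ring $\Omega$ is coherent. Every finitely presented graded $\Omega$-module has the form $Y=\Omega\ot_{\Omega_m}Y_m$, for some $m$ and some finitely generated graded $\Omega_m$-module $Y_m$. The $P$-modules $\Tor_i^S(\ku,Y)$ are finitely generated and vanish for $i>m$. The Koszul complex gives
\begin{align}\label{eq:euler}
(1-t)^mH_{Y_m} = \sum_i(-1)^iH_{\Tor^S_i(\ku,Y)}.
\end{align}

\begin{definition}
We denote by $h(Y)$ the rational function of $v$ and $w$ obtained from \eqref{eq:euler} by the substitution $\tau=\zeta v^{-1}$.
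\end{definition}

Clearly $h$ is additive on short exact sequences. Set
\begin{align*}
\Lambda &= \Q(\zeta)[[v-1,w-1]], & \Delta &= (1-v)(1-w)(1-t)^r,
\end{align*}
and let $\mg$ be the maximal ideal of $\Lambda$. The substitution turns $1-\tau^j$ into a unit of $\Lambda$ for $j\in\I_{p-1}$, and $1-\tau^pw^{-1}$ into $1-t^{-1}$. Therefore $h(Y)\in\Delta^{-1}\Lambda$. The $\Lambda$-module $\Delta^{-1}\Lambda$ is complete in the $\mg$-adic topology, and its submodules are closed.

\subsection{Finitely generated modules}
Let $c\in\N_0$. An $\Omega$-module is \emph{$c$-negligible} if its localization at each prime ideal of height $\leq c$ is zero.

\begin{lemma}\label{lema:negligible}
Let $Y$ be a finitely presented graded $\Omega$-module.
\begin{enumerate}[leftmargin=*,label=\rm{(\roman*)}]
\item\label{item:neg1} If $Y$ is $c$-negligible and $c\geq np$, then $\Delta h(Y)\in\mg^{c-np}$.
\item\label{item:neg2} Every graded submodule $K\subseteq Y$ contains a finitely generated graded submodule $K'$ such that $K/K'$ is $c$-negligible.
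\end{enumerate}
\end{lemma}

\pf
\ref{item:neg1} The support of $Y_m$ has codimension $>c$. Passing to the initial terms of a presentation preserves the Hilbert series and the dimension. The resulting module has a finite filtration by shifts of quotients of $\Omega_m$ by ideals generated by more than $c$ variables. So the product of \eqref{eq:euler} and \eqref{eq:denominator} is a sum of terms, each of which is a monomial times more than $c$ factors $1-\deg y$, for distinct variables $y$. After the substitution, such a factor lies in $\mg$ unless $y$ is one of the $n(p-1)$ variables $s_{j,i}$.

\smallbreak
\ref{item:neg2} A prime ideal $\pg$ is the union of the ascending chain of primes $(\pg\cap\Omega_m)\Omega$. If it has finite height, then it equals one of them. In that case $\Omega_\pg$ is a localization of $\Omega_m\ot\ku(e_i:i>m)$, hence it is noetherian.

We argue by induction on $c$. Let $K'\subseteq K$ be finitely generated, graded, and equal to $K$ at the primes of height $<c$; for $c=0$ take $K'=0$. Being extended from some $\Omega_m$, the module $Y/K'$ has a finite filtration with factors $\Omega/\pg_i$, where each $\pg_i$ is prime. Suppose that $\pg$ has height $c$ and $(K/K')_\pg\neq0$. Then $(K/K')_\pg$ is a nonzero submodule of finite length of $(Y/K')_\pg$, so $\pg$ is one of the $\pg_i$. For each of these finitely many primes, we add to $K'$ finitely many homogeneous elements of $K$ that generate $K_\pg$.
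\epf

\begin{prop}\label{prop:extension}
The function $h$ extends to the finitely generated graded $\Omega$-modules, with values in $\Delta^{-1}\Lambda$, in such a way that:
\begin{enumerate}[leftmargin=*,label=\rm{(\roman*)}]
\item\label{item:ext1} If $Y$ is the direct limit of a sequence $Y^1\twoheadrightarrow Y^2\twoheadrightarrow\cdots$ of finitely presented graded modules, then $h(Y)=\lim h(Y^i)$.
\item\label{item:ext2} $h$ is additive on short exact sequences of finitely generated graded modules.
\end{enumerate}
\end{prop}

\pf
Call a graded surjection $Y'\to Y$ a $c$-approximation if $Y'$ is finitely presented and the kernel is $c$-negligible. These exist by Lemma \ref{lema:negligible} \ref{item:neg2}. Let $Y'$ and $Y''$ be two of them. Divide $Y'\oplus Y''$ by finitely many relations, valid in $Y$, that express the generators of each summand in terms of the other. Both $Y'$ and $Y''$ surject onto the quotient, with finitely presented $c$-negligible kernels. By Lemma \ref{lema:negligible} \ref{item:neg1}, $h(Y')-h(Y'')\in\Delta^{-1}\mg^{c-np}$ for $c \geq np$. We may therefore define $h(Y)$ as the limit of $h(Y')$ when $c\to\infty$.

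\smallbreak
\ref{item:ext1} Apply Lemma \ref{lema:negligible} \ref{item:neg2} to the kernel of $Y^1\to Y$. It shows that $Y^i\to Y$ is a $c$-approximation for large $i$.

\smallbreak
\ref{item:ext2} Let $K\subseteq Y$ be a finitely generated graded submodule, and let $Y'\to Y$ be a $c$-approximation. Choose a finitely generated graded $K'\subseteq Y'$ with image $K$. Then $K'\to K$ and $Y'/K'\to Y/K$ are $c$-approximations. Now let $c\to\infty$.
\epf

\begin{remark}\label{rem:closed}
Let $\Omega\to\cB$ be a morphism of graded algebras that makes $\cB$ a finitely presented $\Omega$-module. Since $\dim\cB$ is countable, every finitely generated graded $\cB$-module $Y$ is a direct limit of finitely presented graded $\cB$-modules as in Proposition \ref{prop:extension} \ref{item:ext1}. Hence, to prove that $h(Y)$ lies in a given closed subset of $\Delta^{-1}\Lambda$ for all such $Y$, it suffices to treat the finitely presented ones.

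For instance, $\lambda Y=0$ implies that $(1-w)h(Y)\in(1-t)^{-r}\Lambda$, and $\mu Y=0$ implies that $(1-v)h(Y)\in(1-t)^{-r}\Lambda$.
\end{remark}

\section{The rank of a module}\label{sec:rank}

\subsection{A degeneration with two parameters}
We grade the algebra $\cO[\lambda^{\pm1},\mu^{\pm1}]\ot U(L)$ by the grading of $\cO$ together with $\deg\lambda=v$ and $\deg\mu=w$; the factor $U(L)$ has trivial degree. Put
\begin{align*}
\hbar &= \lambda^p\mu, & z_i &= \phi_i\mu^{-1}, & \tO &= \cO[\mu,z_1,\dots,z_r].
\end{align*}
Thus $\tO$ is the extended Rees algebra of $I$, so that
\begin{align*}
\tO/(\mu-1) &\simeq \cO, & C\coloneqq\tO/(\mu) &\simeq \bigoplus_{i\in\N_0}I^i/I^{i+1}.
\end{align*}
By \eqref{eq:top}, $\tO[\lambda]$ is a quotient of $P$. Let $\cR^0$ be the subalgebra generated by $\tO[\lambda]$ and $\hbar L$. It is the tensor product over $\ku[\hbar]$ of $\tO[\lambda]$ and the Rees algebra of $U(L)$. Consequently
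\begin{align*}
\cR^0/(\lambda\mu)\simeq\big(\tO[\lambda]/(\lambda\mu)\big)\ot S
\end{align*}
is a graded quotient of $\Omega$, in which the variable $e_i$ stands for the class of $\hbar e_i$.

The derivation $\nabla$, extended linearly in $\lambda$ and $\mu$, preserves $\cR^0$ because $\delta(I)\subseteq I$. Also $\lambda^p\psi=\sum_iz_i\,\hbar e_i\in\cR^0$. By Lemma \ref{lema:curvature} \ref{item:curv2}, $d^p-\lambda^p\psi$ is central in the Ore extension $\cR^0[d;\lambda\nabla]$. We define
\begin{align*}
\cR &= \cR^0[d;\lambda\nabla]/(d^p-\lambda^p\psi), & \deg d &= q\coloneqq\tau v.
\end{align*}
This is a free $\cR^0$-module with basis $1,d,\dots,d^{p-1}$. Note that our substitution for $\tau$ sends $q$ to $\zeta$.

\begin{lemma}\label{lema:syzygy}
Let $\cB$ be either $\cR/(\lambda)$ or $\cR/(\mu)$, and let $Y$ be a finitely presented graded $\cB$-module. Let $Y'$ be the $k$-th syzygy in a resolution of $Y$ by graded free $\cB$-modules of finite rank, and let $\overline Y=\ku\ot_SY'$. Then $\overline Y$ is a finitely generated $P$-module on which $d$ acts with $d^p=0$. For large $k$,
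\begin{align*}
\Tor_i^S(\ku,Y') &= 0 \quad (i>0), & h(Y) &= (-1)^kH_{\overline Y}\big\vert_{\tau=\zeta v^{-1}}.
\end{align*}
\end{lemma}

\pf
The resolution exists by coherence of $\Omega$. The subspace $\sum_ie_iY'$ is stable under $d$, since $\nabla(L)\subseteq\cO\ot L$. On the quotient, $d^p=\sum_iz_ie_i$ acts as zero. The Tor groups vanish for large $k$ because $\cB$ is free over $S$. Finally $h(\cB)=0$, because $1+\zeta+\dots+\zeta^{p-1}=0$. Hence $h(Y)=(-1)^kh(Y')$, and \eqref{eq:euler} applies.
\epf

We now examine the loci $\lambda=0$, $\mu=0$ and $\mu=1$, in this order.

\begin{prop}\label{prop:regular}
If $Y$ is a finitely generated graded $\cR/(\lambda)$-module, then $(1-w)h(Y)\in\Lambda$.
\end{prop}

\pf
The algebra $\cB=\cR/(\lambda)$ is commutative. For $m\geq r$ it is a polynomial algebra, in the $e_i$ with $i>m$, over
\begin{align*}
\cB_m=\tO[e_1,\dots,e_m,d]\Big/\Big(d^p-\sum_{i\in\I_r}z_ie_i\Big).
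\end{align*}
By Remark \ref{rem:closed} we may assume that $Y=\cB\ot_{\cB_m}Y_m$ is finitely presented. We view $\tO$ as a $\cB$-module killed by $d$ and by all the $e_i$.

Take $Y'$ and $\overline Y$ as in Lemma \ref{lema:syzygy}, with $k\geq m$ large. The functor $\ku\ot_S-$ turns a free resolution of $Y'$ into a free resolution of $\overline Y$ over $\tO[d]/(d^p)$. Over the latter ring, $\tO$ has a periodic resolution with differentials $d,d^{p-1},d,\dots$. Therefore
\begin{align*}
\mathsf H(\overline Y)\simeq\Tor_2^{\tO[d]/(d^p)}(\tO,\overline Y)\simeq\Tor_2^{\cB}(\tO,Y')\simeq\Tor_{k+2}^{\cB_m}(\tO,Y_m).
\end{align*}
Let $i\in\I_r$. The algebra $\cB_m[z_i^{-1}]$ is a polynomial algebra over $\tO[z_i^{-1}]$ in $m$ variables, namely $d$ and the $e_l$ with $l\neq i$. Hence $\mathsf H(\overline Y)[z_i^{-1}]=0$.

Thus all the $z_i$ act nilpotently on $\mathsf H(\overline Y)$. It follows that $\mathsf H(\overline Y)$ and its submodules are finitely generated over the subalgebra of $P$ generated by $\mu$ and the $s_{j,i}$. The Hilbert series of its graded submodules then have denominator $(1-w)\prod_{j<p}(1-\tau^j)^n$. We conclude by Lemma \ref{lema:p-complex}, applied to $\overline Y$.
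\epf

\begin{prop}\label{prop:mu-zero}
Assume that $W$ is admissible. If $Y$ is a finitely generated graded $\cR/(\mu)$-module, then
\begin{align*}
(1-v)h(Y)\big\vert_{v=1}\in(1-w)^{-r}\,\Z[\zeta][[w-1]].
\end{align*}
\end{prop}

\pf
By Remark \ref{rem:closed} we may assume that $Y$ is finitely presented. Take $\overline Y$ as in Lemma \ref{lema:syzygy} and let $N=\overline Y/(\lambda-1)\overline Y$. This is a finitely generated $C$-module, graded by monomials in $\tau$ and $w$. It carries an operator $d$ of degree $\tau$ with $d^p=0$ and $[d,f]=\delta(f)$ for $f\in\cO$. By \eqref{eq:specialization},
\begin{align*}
(1-v)h(Y)\big\vert_{v=1}=\pm H_N(\zeta,w).
\end{align*}
Write $N=\bigoplus_iN_i$ according to the exponent of $w$. Each $N_i$ is a finitely generated $\cO/I$-module and is stable under $d$. By Proposition \ref{prop:integral},
\begin{align*}
H_N(\zeta,w)=\sum_iH_{N_i}(\zeta)\,w^i\in\Z[\zeta]((w^{-1})).
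\end{align*}
Here we may evaluate term by term, since $1-\zeta^j\neq0$ for $j\in\I_{p-1}$. On the other hand, $(1-w^{-1})^rH_N(\zeta,w)$ is a Laurent polynomial by \eqref{eq:denominator}. So it belongs to $\Z[\zeta][w^{\pm1}]\subseteq\Z[\zeta][[w-1]]$.
\epf

We shall use the continuous map
\begin{align*}
\rho\colon\Delta^{-1}\Lambda &\to (v-1)^{-r-1}\,\Q(\zeta)[[v-1]], & \rho(F) &= (1-w)F\big\vert_{w=1}.
\end{align*}

\begin{lemma}\label{lema:mu-one}
\begin{enumerate}[leftmargin=*,label=\rm{(\roman*)}]
\item\label{item:mu1} If $T$ is a finitely generated graded module over $\big(\tO[\lambda]/(\lambda\mu)\big)\ot\gr A$, then $\rho(h(T))\in\Q(\zeta)[[v-1]]$.
\item\label{item:mu2} Let $G$ be a finitely generated $\gr A$-module graded by powers of $t$, and let $\lambda$ act as $0$ on $\tO\ot G$. Then $\rho(h(\tO\ot G))$ has constant term $(-1)^n\ell(G)/p^n$.
\end{enumerate}
\end{lemma}

\pf
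The substitution $\tau=\zeta v^{-1}$ turns $(1-v^p)^nH_\cO$ into
\begin{align*}
\Theta(v)=(-v^p)^n\prod_{j\in\I_{p-1}}(1-\zeta^jv^{-j})^{-n}.
\end{align*}
This function is regular at $v=1$, and $\Theta(1)=(-1)^n/p^n$.

\smallbreak
\ref{item:mu1} By Remark \ref{rem:closed} we may assume that $T$ is finitely presented. Filtering by powers of the nilpotent ideal $(e_1,\dots,e_n)$, we may also assume that this ideal kills $T$. Then
\begin{align*}
(1-t)^mH_{T_m} &= (1-t)^n\sum_i(-1)^iH_{N_i}, & N_i &= \Tor_i^{\ku[e_{n+1},\dots,e_m]}(\ku,T_m).
\end{align*}
Each $N_i/(\mu-1)N_i$ is a finitely generated $\cO$-module. By \eqref{eq:specialization}, $\rho(h(T))$ is the product of $\Theta(v)$ and a Laurent polynomial in $v$.

\smallbreak
\ref{item:mu2} Write $G$ as the direct limit of a sequence of surjections of finitely presented graded modules. Their ranks are eventually equal to $\ell(G)$. By Proposition \ref{prop:extension} \ref{item:ext1} we may thus assume that $G$ is extended from a finitely generated $\ku[e_1,\dots,e_m]$-module $G_m$. As $G_m$ is finite over $\ku[e_{n+1},\dots,e_m]$, we have $(1-t)^mH_{G_m}=(1-t)^nf(t)$, where $f$ is a Laurent polynomial and $f(1)=\ell(G)$. By \eqref{eq:specialization}, $\rho(h(\tO\ot G))=\Theta(v)f(v^p)$.
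\epf

\subsection{Lattices}
Let $M$ be an $A$-module generated by a finite-dimensional subspace $M_0$. We put $M$ in trivial degree and consider
\begin{align*}
\cE=\cO[\lambda^{\pm1},\mu^{\pm1}]\ot M.
\end{align*}
By Lemma \ref{lema:curvature} \ref{item:curv3}, $\cE$ is a graded $\cR$-module, where $d$ acts as $\lambda(\delta+a_1)$.

A \emph{lattice} is a finitely generated graded $\cR^0$-submodule $X\subseteq\cE$ such that $X[\hbar^{-1}]=\cE$. For such an $X$, the quotient $X/\lambda\mu X$ is a finitely generated $\Omega$-module. Computing $h(X/\lambda\mu X)$ through the images of $\lambda X$ and of $\mu X$, we find
\begin{align*}
h(X/\lambda X)+v\,h(X/\mu X)=h(X/\mu X)+w\,h(X/\lambda X).
\end{align*}
We may therefore define
\begin{align}\label{eq:chi}
\chi(X)\coloneqq(1-w)\,h(X/\lambda X)=(1-v)\,h(X/\mu X)\in(1-t)^{-r}\Lambda.
\end{align}

\begin{lemma}\label{lema:lattice}
For every lattice $X$, the Laurent series $\chi(X)\vert_{w=1}$ is a power series in $v-1$ with constant term $(-1)^n\ell(\gr M)/p^n$.
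\end{lemma}

\pf
The lattice $X^0=\cR^0M_0$ is the tensor product over $\ku[\hbar]$ of $\tO[\lambda]$ and the Rees module $\bigoplus_j\hbar^jF_jM$. Hence $X^0/\lambda X^0\simeq\tO\ot\gr M$, and the claim holds for $X^0$ by Lemma \ref{lema:mu-one}.

Next let $X'\subseteq X$ be lattices such that $T=X/X'$ is killed by $\mu$. Then $X/\lambda X'$ is a finitely generated $\Omega$-module. Using its submodules $\lambda X/\lambda X'$ and $X'/\lambda X'$, we get
\begin{align*}
h(X/\lambda X)+v\,h(T)=h(T)+h(X'/\lambda X').
\end{align*}
Thus $\chi(X)-\chi(X')=(1-v)(1-w)h(T)$. The same formula holds when $T$ is killed by $\lambda$, as one sees from $X/\mu X'$. For $i\in\I_n$ we have $(\hbar e_i)^p=\hbar^{p-1}\cdot\hbar e_i^{[p]}$ on $\cE$. So Lemma \ref{lema:mu-one} \ref{item:mu1} applies to $T$, and
\begin{align*}
\big(\chi(X)-\chi(X')\big)\big\vert_{w=1}\in(v-1)\,\Q(\zeta)[[v-1]].
\end{align*}
Finally, any lattice $X$ is connected to $X^0$ by finitely many inclusions of these two kinds. Indeed, the lattices $X^0+\lambda^i\mu^jX$ and $X+\lambda^i\mu^jX^0$, with $i,j\in\N_0$, connect $X^0$ and $X$, respectively, to $X^0+X$.
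\epf

\begin{theorem}\label{th:rank}
Assume that $W$ is admissible. Then $p^n$ divides $\ell(\gr M)$ for every finitely generated $A$-module $M$.
\end{theorem}

\pf
Let $X=\cR M_0=\sum_{j<p}\cR^0d^jM_0$. This is both a lattice and an $\cR$-module. By Proposition \ref{prop:regular} and the first expression in \eqref{eq:chi}, $\chi(X)\in\Lambda$. So $\chi(X)$ has a constant term, which can be computed by setting first either $v=1$ or $w=1$.

By Proposition \ref{prop:mu-zero} and the second expression in \eqref{eq:chi}, the constant term lies in $\Z[\zeta]$. By Lemma \ref{lema:lattice}, it equals $(-1)^n\ell(\gr M)/p^n$. Since $\Z[\zeta]\cap\Q=\Z$, the theorem follows.
\epf

\section{Zero divisors}

\subsection{Algebraically closed fields}
In this subsection $\ku$ is algebraically closed and $L$ has arbitrary dimension.

A \emph{Sylvester rank function} on a ring $R$ assigns a real number $\rk M\geq0$ to each isomorphism class of finitely presented modules. It is required to be additive on direct sums, to satisfy $\rk R=1$, and to satisfy
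\begin{align}\label{eq:sylvester}
\rk M_3\leq\rk M_2\leq\rk M_1+\rk M_3
\end{align}
whenever $M_1\to M_2\to M_3\to0$ is exact. We shall use a theorem of Malcolmson \cite{Ma}, see also \cite[Chapter 7]{Sc}: \emph{if such a function takes integer values, then there is a ring homomorphism from $R$ to a division ring $D$ such that $\rk M=\dim_DD\ot_RM$.}

We also observe that a direct limit of rings over a directed set embeds in an ultraproduct of those rings. Hence direct limits preserve the property of being embeddable in a division ring.

\begin{theorem}\label{th:intermediate}
Let $W\neq0$ be a finite-dimensional subspace of $L$. The following are equivalent:
\begin{enumerate}[leftmargin=*,label=\rm{(\roman*)}]
\item\label{item:int1} $W$ is admissible.
\item\label{item:int2} $U_W(L)$ is a domain.
\item\label{item:int3} $U_W(L)$ embeds in a division ring.
\end{enumerate}
\end{theorem}

\pf
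Clearly \ref{item:int3} implies \ref{item:int2}. Suppose that $0\neq x\in W$ and $x^{[p]}=cx$ with $c\in\ku$. Then $x(x^{p-1}-c)=0$ in $U_W(L)$, and both factors are nonzero by the PBW theorem. So \ref{item:int2} implies \ref{item:int1}.

Assume \ref{item:int1}. The algebra $A=U_W(L)$ is the direct limit of the $U_W(L')$, where $L'\supseteq W$ runs over the restricted subalgebras of at most countable dimension. We may thus suppose that $\dim L$ is at most countable.

\smallbreak
We first prove \ref{item:int2}. Let $0\neq a\in A$ have symbol $\sigma$ and left annihilator $J$. For $M=A/J$ we have $\gr M=\gr A/\gr J$, and this module surjects onto $(\gr A)\sigma$. Since $\gr A$ is torsion-free over $S'$, we get $0<\ell(\gr M)\leq p^n$. By Theorem \ref{th:rank}, $\ell(\gr M)=p^n$. Hence $\ell(\gr J)=0$, so that $\gr J=0$ and $J=0$.

\smallbreak
To prove \ref{item:int3}, let $\widetilde A=\bigoplus_j\hbar^jF_jA$. By the Schreier refinement theorem, $\ell$ extends to an additive function on the $\widetilde A$-modules killed by a power of $\hbar$. It is finite on the finitely generated ones.

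Let $Q$ be a finitely generated graded $\widetilde A$-module, let $Q'$ be its quotient by the $\hbar$-torsion, and let $M=Q/(\hbar-1)Q$. The modules $\hbar^jQ/\hbar^{j+1}Q\simeq Q/(\hbar Q+\ker\hbar^j)$ form a sequence of surjections with direct limit $Q'/\hbar Q'$. Their ranks stabilize, so
\begin{align}\label{eq:rank}
\rk M\coloneqq\lim_{j\to\infty}\frac{\ell(Q/\hbar^jQ)}{j\,p^n}=\frac{\ell(Q'/\hbar Q')}{p^n}.
\end{align}
This number depends only on $M$. Indeed $Q'[\hbar^{-1}]=M[\hbar^{\pm1}]$. If $Q''$ comes from another choice, then we may multiply it by a power of $\hbar$ and assume that $\hbar^jQ'\subseteq Q''\subseteq Q'$ for some $j$. Computing $\ell(Q'/\hbar Q'')$ in two ways gives $\ell(Q'/\hbar Q')=\ell(Q''/\hbar Q'')$.

Taking for $Q$ a Rees module of $M$, we see that $\rk M=\ell(\gr M)/p^n$, which is an integer by Theorem \ref{th:rank}. Any exact sequence $M_1\to M_2\to M_3\to0$ of finitely generated modules comes from an exact sequence $Q_1\to Q_2\to Q_3\to0$: choose compatible Rees modules $Q_1$ and $Q_2$, and let $Q_3$ be the cokernel. The limit in \eqref{eq:rank} then gives \eqref{eq:sylvester}. So $\rk$ is an integer-valued Sylvester rank function, and it comes from a homomorphism $A\to D$ to a division ring.

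If $a\neq0$, then $\gr(A/Aa)$ is a proper quotient of $\gr A$. Hence $\rk(A/Aa)<1$, and the image of $a$ in $D$ is not zero.
\epf

\begin{theorem}\label{th:main}
Let $L$ be a restricted Lie algebra over an algebraically closed field of characteristic $p>0$. The following are equivalent:
\begin{enumerate}[leftmargin=*,label=\rm{(\roman*)}]
\item\label{item:main1} $L$ is torsion-free.
\item\label{item:main2} $\ug(L)$ is a domain.
\item\label{item:main3} $\ug(L)$ embeds in a division ring.
\end{enumerate}
\end{theorem}

\pf
If \ref{item:main1} holds, then every finite-dimensional subspace $W$ is admissible. As $\ug(L)=\varinjlim U_W(L)$, Theorem \ref{th:intermediate} gives \ref{item:main2} and \ref{item:main3}. Evidently \ref{item:main3} implies \ref{item:main2}. If $L'\neq0$ is a finite-dimensional restricted subalgebra, then $\ug(L')\subseteq\ug(L)$ is a finite-dimensional algebra with a nonzero proper ideal, so it is not a domain. Thus \ref{item:main2} implies \ref{item:main1}.
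\epf

\subsection{Other fields}
Over an imperfect field there is an abelian counterexample, which is well known in the theory of group schemes. Namely, if $c\notin\ku^p$, then $x_1y_2-x_2y_1$ is a nonzero nilpotent element of
\begin{align*}
\ku[x_1,y_1,x_2,y_2]/(x_1^p-cy_1^p,\ x_2^p-cy_2^p).
\end{align*}
The construction below also covers the perfect fields.

\begin{lemma}\label{lema:example}
Let $K=\ku(\alpha)$ be a field extension of finite degree $n\geq2$. There is a finitely generated nilpotent torsion-free restricted Lie algebra $L$ over $\ku$ such that $\ug(L)$ is noetherian and $L\ot K$ contains an element $u\neq0$ with $u^{[p]}=0$.
\end{lemma}

\pf
The companion matrix $T$ of the minimal polynomial of $\alpha$ has an eigenvector $s^0\in K^n$, and none in $\ku^n$. Let $s=(s_1,\dots,s_n)$ be a column of variables. Let $f_1,\dots,f_m$ be the products of the $2\times2$ minors of the matrix $(s,Ts)$ with the powers $s_l^{p-2}$, $l\in\I_n$. These are forms of degree $p$ that vanish at $s^0$ and have no nontrivial common zero in $\ku^n$.

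In the free associative algebra on $x_1,\dots,x_n$, put $x(s)=\sum_is_ix_i$ and write
\begin{align*}
x(s)^p=\sum_is_i^px_i^p+\sum_\gamma s^\gamma y_\gamma.
\end{align*}
Here $s^\gamma$ runs over the monomials of degree $p$ other than the $s_i^p$, and $y_\gamma$ is the sum of all words of multidegree $\gamma$. The $y_\gamma$ are linearly independent, and they are Lie elements by Jacobson's formula.

Let $\mathfrak n$ be the direct sum of the free nilpotent Lie algebra of class $p$ on $x_1,\dots,x_n$ and an abelian Lie algebra with basis $y_1,\dots,y_n$. We grade it by $\N$, with the $x_i$ in degree $1$ and the $y_i$ in degree $p$. The polynomial $y(s)=\sum_is_i^py_i+\sum_\gamma s^\gamma y_\gamma$ has linearly independent coefficients in $\mathfrak n_p$. So there is a linear map $\pi\colon\mathfrak n_p\to\ku^m$ with $\pi(y(s))=(f_1(s),\dots,f_m(s))$.

Let $\g=\mathfrak n/\ker\pi$. All $p$-th powers of elements of $\g$ are central in $U(\g)$. We consider the noetherian graded algebra
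\begin{align*}
A=U(\g)/(x_i^p-y_i: i\in\I_n).
\end{align*}
Let $\mathbf B$ be a homogeneous basis of $\g_{\geq2}$. As in Lemma \ref{lema:pbw}, $A$ has a basis of ordered monomials in the $x_i$, with exponents $<p$, and in the elements of $\mathbf B$. In particular the domain $U(\g_{\geq2})$ is a subalgebra of $A$. Let $L\subseteq A$ be the span of the $x_i$ and the $b^{p^j}$, with $b\in\mathbf B$ and $j\in\N_0$. It is the restricted Lie algebra generated by $\g$. It is graded and nilpotent, and $\ug(L)\simeq A$ by comparison of bases.

In $A$ we have $x(s)^p=y(s)$, so $u=x(s^0)$ satisfies $u^{[p]}=0$. Suppose that $L$ has a nonzero algebraic element. Its homogeneous component $x$ of highest degree is then nilpotent in $A$. If $x$ has degree $\geq2$, this is impossible because $x\in U(\g_{\geq2})$. Otherwise $x=x(s)$ with $0\neq s\in\ku^n$. Then $x^p=y(s)$ is a nonzero element of $U(\g_{\geq2})$, which is again a contradiction.
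\epf

\begin{theorem}\label{th:counterexample}
Let $\ku$ be a field of characteristic $p>0$ that is not algebraically closed. There is a finitely generated nilpotent torsion-free restricted Lie algebra over $\ku$ whose restricted enveloping algebra is not a domain.
\end{theorem}

\pf
Take $K$, $n$, $L$ and $u$ as in Lemma \ref{lema:example}. The direct sum $L^n$ is finitely generated, nilpotent and torsion-free. The algebra $\ug(L^n)=\ug(L)^{\ot n}$ is noetherian, being a quotient of $U(\g^n)$. Suppose that it is a domain, and let $D$ be its division ring of fractions. Then $D_K=D\ot K$ has dimension $n$ as a left vector space over $D$.

Let $u_i\in D_K$ be the copy of $u$ in the $i$-th summand. The $u_i$ commute, $u_i^p=0$, and $u_1\cdots u_n\neq0$. Consider the left ideals
\begin{align*}
D_K\supseteq D_Ku_1\supseteq D_Ku_1u_2\supseteq\dots\supseteq D_Ku_1\cdots u_n\supsetneq0.
\end{align*}
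All these inclusions are strict. Indeed, if $a=u_1\cdots u_{j-1}$ satisfies $a=b\,a\,u_j$ for some $b\in D_K$, then $a=b^pa\,u_j^p=0$. Hence $\dim_DD_K\geq n+1$, a contradiction.
\epf

\end{document}
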